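\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{microtype,amssymb,geometry,hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Vortex states and concentric bubble towers]{Vortex states and
concentric bubble towers of every height for the energy-critical
Schr\"odinger equation in dimensions three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct pure bubble towers for the focusing energy-critical nonlinear
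Schr\"odinger equation in dimensions three, four and five. For every
$J\ge2$, a forward-global $H^3$ solution approaches in the energy space a
sum of $J$ concentric stationary states, with no radiation and with scales
$c_jt^{-\alpha_j}$, where $0=\alpha_1<\dots<\alpha_J$. The earlier
constructions for this equation have two bubbles and require dimension at
least six. Our profile is a vortex of degree $m\ge3$, whose zero on the
axis raises the interaction exponent from $\frac{n-2}{2}$ to
$m+\frac{n-2}{2}$. One energy--virial estimate for the time derivative
controls all the scales. The solutions are bounded in $H^1$ and converge to
a single vortex in $H^s$ for $s<1$, while their $H^2$ norms grow like
$t^{\alpha_J}$. This exponent tends to infinity with $J$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the focusing energy-critical Schr\"odinger equation
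\begin{equation}\label{nls}
 iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=\frac{n+2}{n-2},
 \quad x\in\R^n .
\end{equation}
It conserves the mass $\|u\|_2^2$ and the energy
$E(u)=\frac12\|\nabla u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$. Soliton
resolution predicts that a global solution bounded in $\dot H^1$ splits
into a free wave and finitely many modulated solutions of
\begin{equation}\label{stat}
 -\Delta Q=f(Q),\qquad Q\in\dot H^1(\R^n;\mathbb C).
\end{equation}
We call such a solution a pure tower of height $J$ if the free wave is zero
and there are $J$ bubbles with one center and asymptotically separated
scales.

Jendrej \cite{J} constructed a pure tower of height two for $n\ge7$, and
Jendrej, Li and Xu \cite{JLX} did so for $n=6$. Both use the ground state
$W=(1+\frac{|x|^2}{n(n-2)})^{-\frac{n-2}2}$. The inner scale then obeys
$\lambda\lambda'\approx-c\lambda^{\frac{n-2}2}$, and this law has no
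positive global solution when $n\le5$. For $n=3,4$ the ground state does
not even have finite mass. Two questions remain. Does \eqref{nls} have pure
towers in the dimensions $3\le n\le5$? Is there a bound on their height?
We show that towers of every height exist in each of these dimensions.

\subsection{Main results}
Let $n\in\{3,4,5\}$ and fix an integer $m\ge3$. We write
$x=(\rho\cos\phi,\rho\sin\phi,x')$ with $x'\in\R^{n-2}$, and set
\begin{equation*}
 r=|x|,\qquad \ell=n-2,\qquad \nu=m+\frac\ell2>3,\qquad
 F_\lambda=\lambda^{-\frac\ell2}F\Big(\frac{\cdot}{\lambda}\Big),\qquad
 \Lambda=\frac\ell2+x\cdot\nabla .
\end{equation*}
The flow preserves the class
\begin{equation*}
 \cE=\{u\in\dot H^1(\R^n):u=e^{im\phi}w(\rho,|x'|)\}.
\end{equation*}
Section~\ref{sec:vortex} provides a solution $Q=e^{im\phi}|Q|\in\cE$ of
\eqref{stat} which minimizes the Sobolev quotient in $\cE$. Its first
Taylor term at zero is $A(x_1+ix_2)^m$ with $A>0$. Its mass and its
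interaction coefficient are the finite positive numbers
\begin{equation*}
 M=\|Q\|_2^2,\qquad C_*=A\int_{\R^n}\rho^m|Q|^p\,dx .
\end{equation*}
We define the exponents and the scale constants by
\begin{equation}\label{exponents}
 \alpha_j=\frac12\Big[\Big(\frac{\nu}{\nu-2}\Big)^{j-1}-1\Big],\qquad
 c_1=1,\qquad c_j^{\nu-2}=\frac{M\alpha_j}{C_*}\,c_{j-1}^{\nu}\quad(j\ge2).
\end{equation}

\begin{theorem}[Pure towers of every height]\label{th:tower}
Let $n\in\{3,4,5\}$, $m\ge3$ and $J\ge2$. There exist $T_0>0$ and a
solution $u\in C([T_0,\infty);H^3\cap\cE)$ of \eqref{nls} such that
\begin{equation}\label{tower}
 \Big\|u(t)-\sum_{j=1}^J(-i)^{j-1}Q_{c_jt^{-\alpha_j}}\Big\|_{\dot H^1}
 \lesssim t^{-\frac1{2\nu}} .
\end{equation}
Its mass is $M$ and its energy is $JE(Q)$.
\end{theorem}

For the quintic equation on $\R^3$ and $m=3$, the first exponents are
$0,\frac23,\frac{20}9,\frac{158}{27}$. In the limit the outer bubble holds
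all the mass, while the energy $(J-1)E(Q)$ moves to infinite frequency.

\begin{theorem}[Growth of Sobolev norms]\label{th:growth}
The solution constructed for Theorem~\ref{th:tower} is bounded in $H^1$ and
converges to $Q$ in $H^s$ for $0\le s<1$. For $1<s\le2$,
\begin{equation}\label{growth}
 \lim_{t\to\infty}t^{-(s-1)\alpha_J}\|u(t)\|_{\dot H^s}
 =c_J^{1-s}\|Q\|_{\dot H^s}.
\end{equation}
In particular, for every $N$ some forward-global $H^3$ solution is bounded
in $H^1$ and satisfies $\|u(t)\|_{H^2}\ge t^N$ for all large $t$.
\end{theorem}

These solutions are not radial. We do not decide whether towers of the
ground state $W$ exist for $n\le5$, and we do not treat the degrees
$m=1,2$.

\subsection{Relation to previous work}
Kenig and Merle \cite{KM} determined the radial dynamics below the energy
of $W$ for $3\le n\le5$, and Duyckaerts and Merle \cite{DM} treated the
threshold. In dimension three, Ortoleva and Perelman \cite{OP} and Schmid
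\cite{Schmid} constructed solutions with one concentrating ground state and
a radiation term. For radial two-bubbles with $n\ge7$, Jendrej \cite{J}
obtained the rate $|t|^{-2/(n-6)}$ and a right angle between the phases.
This rate is the value of $\alpha_2$ in \eqref{exponents} at $m=0$.

Infinite-time towers of arbitrary height were constructed by del Pino,
Musso and Wei \cite{DMW} for the critical heat equation with $n\ge7$, and
by Hwang and Kim \cite{HK} for equivariant wave maps of degree at least
three. Yin \cite{Yin} constructed towers for equivariant Schr\"odinger
maps. In low dimensions radial symmetry can rule out towers altogether. See
R.~Shen \cite{Shen} for the three-dimensional wave equation and T.~Kim
\cite{Kim} for the heat equation.

Stationary states with faster decay than $W$ were used by Yuan \cite{Yuan}
for wave multi-solitons and by Sun, Wei and Yang \cite{SWY} for the
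Brezis--Nirenberg problem. Chen, Holmer and S.~Shen \cite{CHS} constructed
nonradial two-bubble towers for the three-dimensional quintic wave equation
from a sign-changing state. They showed that a leading harmonic of degree
$k$ produces the interaction exponent $k+\frac12$. Our
Lemma~\ref{lem:force} uses the same moment computation for the vortex.

The vortex comes from the hyperbolic minimization problem of Mancini and
Sandeep \cite{MS}. Nondegeneracy for that problem is studied by Ganguly and
Sandeep \cite{GS}, and Appendix~\ref{app} gives a direct proof of the case
needed here. We follow the backward construction of Merle \cite{Merle} and
Martel \cite{Martel}, with the topological selection of C\^ote, Martel and
Merle \cite{CMM} and the modulation scheme of \cite{J}. Energy estimates
with a virial correction appear in Rapha\"el and Szeftel \cite{RS}, above
the energy regularity in Rapha\"el and Rodnianski \cite{RR}, and around a
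whole tower in \cite{HK}.

\subsection{Outline of the proofs}
Section~\ref{sec:vortex} shows that the linearization at $Q$ has two zero
modes in $\cE$, the phase and the dilation, and constructs a pair of
exponential modes.

\paragraph{The scales.}
Two neighboring bubbles have interaction energy
$-C_*(\lambda_j/\lambda_{j-1})^\nu\cos(\theta_j-\theta_{j-1})$ to leading
order. When $\theta_j-\theta_{j-1}=-\frac\pi2$, the inner bubble loses mass
according to
\begin{equation*}
 M\lambda_j\lambda_j'=-C_*\Big(\frac{\lambda_j}{\lambda_{j-1}}\Big)^\nu .
\end{equation*}
The powers $\lambda_j=c_jt^{-\alpha_j}$ solve this system. The force on
bubble $j$ thus has size $\lambda_j^2/t$.

\paragraph{The remainder.}
A remainder $g$ changes this force by a quadratic expression. For large $J$
the bound $\|\nabla g\|_2^2$ is of no use, since the squared error made by
the outer pair already exceeds $\lambda_J^2/t$. Section~\ref{sec:static}
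proves instead the bound $\lambda_j^2\|\Delta g\|_2^2$, so that
$\|\Delta g\|_2\lesssim t^{-3/4}$ suffices for every $j$. This last
estimate follows from energy conservation and
$\|\nabla u_t\|_2\lesssim t^{-1}$. In Section~\ref{sec:dynamics} we bound
$u_t$ by a virial correction to the energy of the linearized equation. We
then choose terminal data by solving an elliptic problem, select the
unstable parameters, and pass to the limit.

\section{The stationary vortex and its linearization}\label{sec:vortex}

We first determine the behavior of $Q$ at zero and at infinity, and then
study its quadratic form. Throughout,
$\ip uv=\Re\int u\bar v$, $\|g\|=\|\nabla g\|_2$ and $2^*=p+1$. All
functions on $\R^n$, other than weights and potentials, have the symmetry
of $\cE$. We regard $f$ as a map of $\R^2$. It is of class $C^2$ since
$p\ge\frac73$. Equation \eqref{nls} reads $iu_t=E'(u)$, where
$E'(u)=-\Delta u-f(u)$.

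\subsection{Hardy inequalities in the vortex class}
A function in $\cE$ contains only spherical harmonics of degree at least
$m$. Since $m(m+\ell)+\frac{\ell^2}4=\nu^2$, Hardy's inequality takes the
form $\nu\|g/r\|_2\le\|g\|$. Let $\chi\ge0$ be radial, bounded and
Lipschitz, with $|\nabla\chi|\le\chi/r$. The identity
$\|\chi g\|^2=\ip{-\Delta g}{\chi^2g}+\|g\nabla\chi\|_2^2$ gives
\begin{equation}\label{weighted}
 (1-\nu^{-2})\|\chi g\|^2\le\ip{-\Delta g}{\chi^2g}.
\end{equation}
Taking $\chi=(r+\eps)^{-1}$ and letting $\eps\downarrow0$, we obtain
\begin{equation}\label{rellich}
 \|g/r^2\|_2\lesssim\|g/r\|\lesssim\|\Delta g\|_2,
 \qquad g\in\cE\cap\dot H^2 .
\end{equation}

\subsection{The hyperbolic reduction and the leading harmonic}
Let $\HH=\{(\rho,x'):\rho>0\}$ carry the metric
$\rho^{-2}(d\rho^2+|dx'|^2)$, and put $\kappa=m^2-\frac{\ell^2}4>0$. For
$u=\rho^{-\frac\ell2}e^{im\phi}v(\rho,x')$, integration by parts in $\rho$
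yields
\begin{equation}\label{reduction}
 \|u\|^2=2\pi\int_\HH\big(|\nabla_\HH v|^2+\kappa|v|^2\big),\qquad
 \int_{\R^n}|u|^{p+1}=2\pi\int_\HH|v|^{p+1}.
\end{equation}
The axis has zero capacity, so this identifies $\cE$ with the functions in
$H^1(\HH)$ that are radial in $x'$. The exponent $p$ is subcritical on
$\HH$, which has dimension $n-1$. By \cite{MS}, the Sobolev quotient
associated with \eqref{reduction} has a positive minimizer $q$ in
$H^1(\HH)$, and after an isometry $q$ is a nonincreasing function of the
distance $s$ to the point $(1,0)$. After multiplication by a constant,
\begin{equation}\label{ode}
 q''+\ell\coth s\,q'-\kappa q+q^p=0,\qquad q'(0)=0,\qquad
 \cosh s=\frac{1+r^2}{2\rho}.
\end{equation}
Then $Q=\rho^{-\frac\ell2}e^{im\phi}q(s)$ belongs to $\cE$ and solves
\eqref{stat}.

\begin{lemma}[Decay and leading harmonic]\label{lem:profile}
For every $k\ge0$ we have $\Lambda^kQ\in\cE$ and
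\begin{equation}\label{decay}
 |\Lambda^kQ|\lesssim_k|Q|\lesssim r^{-\frac\ell2}\min(r,r^{-1})^\nu .
\end{equation}
With $H_m=(x_1+ix_2)^m$, there is $A>0$ such that
\begin{equation}\label{jet}
 |Q-AH_m|+|\Lambda Q-\nu AH_m|\lesssim r^{m+2}\quad\text{on }\R^n .
\end{equation}
\end{lemma}
\begin{proof}
Since $q$ is monotone and belongs to $L^2(\HH)$, we have
$q\lesssim e^{-\ell s/2}$ and hence $q^{p-1}\lesssim e^{-2s}$. At infinity
\eqref{ode} is therefore a linear equation whose coefficients differ by
$O(e^{-2s})$ from constant ones. The characteristic roots are $-\nu$ and
$m-\frac\ell2>0$. The Volterra equation for the decaying solution gives, for
some $A'>0$,
\begin{equation*}
 q=A'e^{-\nu s}(1+O(e^{-2s})),\qquad q'=-\nu A'e^{-\nu s}(1+O(e^{-2s})).
\end{equation*}
Put $\sigma=1/\cosh s$ and $D=\sigma\partial_\sigma=-\coth s\,\partial_s$.
The function $q$ is smooth and even in $s$, hence smooth in
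$\sigma\in(0,1]$. Differentiating \eqref{ode}, we find
$|D^kq|\lesssim_kq\asymp\sigma^\nu$. Moreover,
\begin{equation*}
 \rho^{-\frac\ell2}e^{im\phi}\sigma^\nu=\frac{2^\nu H_m}{(1+r^2)^\nu},\qquad
 \Lambda Q=\rho^{-\frac\ell2}e^{im\phi}\,\frac{1-r^2}{1+r^2}\,Dq .
\end{equation*}
All Euler derivatives of $\frac{1-r^2}{1+r^2}$ are bounded. This proves
\eqref{decay}, and \eqref{jet} follows from $\sigma\le2r$. Finally
$|\nabla_\HH\log r|\le1$, so the function on $\HH$ which corresponds to
$\Lambda^kQ$ has gradient $O_k(q)$.
\end{proof}

Since $\nu>3$, \eqref{decay} implies $(1+r^2)\Lambda^kQ\in L^2$. By
\eqref{stat} and its derivative in the scale, $Q,\Lambda Q\in H^2$.
Integration by parts gives $\ip{\Lambda Q}Q=-M$.

\subsection{The zero modes and the exponential modes}
We write $g=g_{\rm r}+ig_{\rm i}$, where $e^{-im\phi}g_{\rm r}$ and
$e^{-im\phi}g_{\rm i}$ are real. The operator $L=-\Delta-f'(Q)$ acts by
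\begin{equation*}
 Lg=L_+g_{\rm r}+iL_-g_{\rm i},\qquad
 L_+=-\Delta-p|Q|^{p-1},\qquad L_-=-\Delta-|Q|^{p-1}.
\end{equation*}
We consider $L_\pm$ on functions with real amplitude. The next result is
proved in Appendix~\ref{app}.

\begin{proposition}[The kernel in the vortex class]\label{pr:kernel}
In $\cE$, the form of $L_-$ is nonnegative and $\ker L_-=\R Q$. The form of
$L_+$ is nonnegative on a hyperplane and $\ker L_+=\R\Lambda Q$.
\end{proposition}

For the ground state, the counterpart of the following lemma is in
\cite{DM,J}.

\begin{lemma}[Exponential modes and coercivity]\label{lem:modes}
There are $\gamma>0$ and linearly independent $Y^\pm\in H^2$ with
$rY^\pm\in L^2$ and
\begin{equation}\label{modes}
 L(iY^\pm)=\pm\gamma Y^\pm,\qquad \ip{\Lambda Q}{Y^\pm}=\ip{iQ}{Y^\pm}=0 .
\end{equation}
With $\mathcal Z=\{Q,i\Lambda Q,Y^+,Y^-\}$, there are $0<c_0<1$ and $C$
such that
\begin{equation}\label{coer1}
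 \ip{Lg}g\ge c_0\|g\|^2-C\sum_{Z\in\mathcal Z}\ip gZ^2,\qquad g\in\cE .
\end{equation}
\end{lemma}
\begin{proof}
Put $V=(p-1)|Q|^{p-1}$ and $G_\gamma=L_-(L_-^2+\gamma^2)^{-1}$. The
operator $K_\gamma=V^{\frac12}G_\gamma V^{\frac12}$ on $L^2$ is compact and
nonnegative. It is norm continuous in $\gamma>0$ and tends to zero as
$\gamma\to\infty$. The function $Q+\Lambda Q$ is orthogonal to $\ker L_-$,
and the form of $L_+$ on it equals $\ip{L_+Q}Q<0$. A spectral truncation
gives $\psi$ with $\ip{L_+\psi}\psi<0$ and with compact $L_-$-spectral
support in $(0,\infty)$. For small $\gamma$,
\begin{equation*}
 \ip{G_\gamma^{-1}\psi}\psi=\ip{(L_-+\gamma^2L_-^{-1})\psi}\psi<\ip{V\psi}\psi ,
\end{equation*}
so $\|K_\gamma\|_{L^2\to L^2}>1$. Hence $K_\gamma\varphi=\varphi\ne0$ for
some $\gamma>0$. We set
\begin{equation*}
 Y_{\rm i}=G_\gamma V^{\frac12}\varphi,\qquad
 Y_{\rm r}=\gamma(L_-^2+\gamma^2)^{-1}V^{\frac12}\varphi,\qquad
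 Y^\pm=Y_{\rm r}\pm iY_{\rm i}.
\end{equation*}
Then $L_-Y_{\rm r}=\gamma Y_{\rm i}\ne0$ and
$L_+Y_{\rm i}=-\gamma Y_{\rm r}$. This gives the first identity in
\eqref{modes}, and pairing it with $\ker L$ gives the others. We can write
it as $(-\Delta\pm i\gamma)(iY^\pm)=f'(Q)(iY^\pm)$. The Fourier transform
of the right side is in $H^1$, so $rY^\pm\in L^2$.

The potential defines a compact form on $\cE$. If \eqref{coer1} failed, a
weak limit would therefore give $g\ne0$ orthogonal to $\mathcal Z$ with
$\ip{Lg}g\le0$. We have
$\ip{L_+Y_{\rm i}}{Y_{\rm i}}=-\ip{L_-Y_{\rm r}}{Y_{\rm r}}<0$. By
Proposition~\ref{pr:kernel}, $L_+$ is nonnegative on the $L_+$-orthogonal
complement of $Y_{\rm i}$. This complement contains $g_{\rm r}$, because
$\ip{g_{\rm r}}{Y_{\rm r}}=0$. Thus both terms of $\ip{Lg}g$ vanish, and
Cauchy--Schwarz for nonnegative forms gives $g_{\rm r}\in\R\Lambda Q$ and
$g_{\rm i}\in\R Q$. Since $\ip{\Lambda Q}Q\ne0$, orthogonality to $Q$ and
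$i\Lambda Q$ forces $g=0$.
\end{proof}

\section{The tower and its static estimates}\label{sec:static}

In this section $t$ is a large parameter. We compute the force on each
bubble and show that it survives the addition of a remainder which is small
in $\dot H^2$.

\subsection{Frames and overlaps}
Let $y=(\log\lambda_j,\theta_j)_{1\le j\le J}\in\R^{2J}$. For a profile
$\varphi$ we write $\varphi_j=e^{i\theta_j}\varphi_{\lambda_j}$, and we set
\begin{equation*}
 U=U(y)=\sum_jQ_j,\qquad R=E'(U)=\sum_jf(Q_j)-f(U),\qquad
 L_U=-\Delta-f'(U).
\end{equation*}
The indices $a,b$ run over the $2J$ coordinates of $y$, and $j$ denotes the
bubble to which $a$ belongs. Thus $\partial_aU$ is $-(\Lambda Q)_j$ or
$iQ_j$. The reference path $y^*(t)$ is given by
\begin{equation*}
 \lambda_j^*=c_jt^{-\alpha_j},\qquad\theta_j^*=-(j-1)\frac\pi2,\qquad
 U^*(t)=U(y^*(t)).
\end{equation*}
We always assume $|y-y^*(t)|\le1$. Constants may depend on $n,m,J$, and
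$o(1)$ refers to $t\to\infty$, uniformly in these $y$.

Put $\eps_j=(\lambda_j/\lambda_{j-1})^\nu$ for $j\ge2$ and $\eps_1=\eps_2$.
By \eqref{exponents}, $(\nu-2)\alpha_j=1+\nu\alpha_{j-1}$. Hence
\begin{equation}\label{sizes}
 \eps_j\asymp\frac{\lambda_j^2}t,\qquad
 \frac{\lambda_j}{\lambda_{j-1}}\lesssim t^{-\frac1{\nu-2}}\qquad(j\ge2).
\end{equation}
Let $e_j=\min(r/\lambda_j,\lambda_j/r)^\nu$, and let $\bar e$ and
$\underline e$ be the largest and the second largest of these numbers. Then
$e_je_k\lesssim\eps_j$ for $k\ne j$, and $\underline e\lesssim t^{-1/2}$. We
expand $f$ about the bubble with the largest envelope and use
$\partial_aR=L_U\partial_aU=(f'(Q_j)-f'(U))\partial_aU$. By \eqref{decay},
\begin{equation}\label{Rpoint}
 r^{\frac{n+2}2}|R|\lesssim\bar e^{\,p-1}\underline e
 \lesssim\sum_k\eps_ke_k^{p-2},\qquad
 r^{\frac{n+2}2}|\partial_aR|\lesssim\eps_j\bar e^{\,p-2}.
\end{equation}
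Since $(p-2)\nu>1$, integration gives
\begin{equation}\label{Rnorm}
 \|(1+r^2)R\|_2\lesssim t^{-1},\qquad
 \|(r+r^2)\partial_aR\|_2\lesssim\eps_j\lesssim\frac{\lambda_j^2}t .
\end{equation}
For $k<j$ we also have
\begin{equation}\label{overlap}
 \int|Q_j||Q_k|\lesssim\int_0^\infty e_je_k\,r\,dr
 \lesssim\lambda_j^2\Big(\frac{\lambda_j}{\lambda_k}\Big)^{\nu-2}
 \lesssim\frac{\lambda_j^2}t .
\end{equation}
Together with $\ip{\Lambda Q}Q=-M$, this yields
\begin{equation}\label{Omega}
 \Omega:=\big(\lambda_j^{-2}\ip{i\partial_bU}{\partial_aU}\big)_{ab}
 =\Omega_0+O(t^{-1}),\qquad
 \Omega_0=\bigoplus_{j=1}^J\begin{pmatrix}0&-M\\M&0\end{pmatrix}.
\end{equation}

We use the notation
\begin{equation*}
 \ip gZ_j=\lambda_j^{-2}\ip g{Z_j},\qquad
 \cO(g)=\sum_j\sum_{Z\in\mathcal Z}|\ip gZ_j|,\qquad
 \cE_y=\{g\in\cE:\ip g{i\partial_aU}=0\text{ for all }a\}.
\end{equation*}
Hardy's inequality gives $|\ip gZ_j|\lesssim\|rZ\|_2\|g\|$. Let
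$\varphi,\psi\in\cE$ be fixed, $Z\in\mathcal Z$, $k\ne j$, $d\in\{1,2\}$
and $\|g\|=o(1)$. Then
\begin{equation}\label{decouple}
 \begin{gathered}
 \Big\|f^{(d)}(U+g)-\sum_lf^{(d)}(Q_l)\Big\|_{\frac{2^*}{p-d}}=o(1),\\
 \big\||Q_j|^{p-d}\varphi_k\big\|_{\frac{2^*}{p-d+1}}
 +\int|\nabla\psi_j||\nabla\varphi_k|+|\ip{\varphi_k}Z_j|=o(1).
 \end{gathered}
\end{equation}
Indeed, $f^{(d)}:L^{2^*}\to L^{2^*/(p-d)}$ is uniformly continuous on
bounded sets. We may therefore replace each profile by one supported in an
annulus, and the supports in different frames are then disjoint.

\subsection{The interaction and the reference path}
We set $\delta=1/\nu$ and define a vector field $\cV$ on $\R^{2J}$ by
$\cV_1=(0,0)$ and
\begin{equation*}
 \cV_j(y)=\frac{C_*\eps_j}{M\lambda_j^2}
 \big(\sin(\theta_j-\theta_{j-1}),\ \nu\cos(\theta_j-\theta_{j-1})\big),
 \qquad j\ge2 .
\end{equation*}
Then $|\cV(y)|\lesssim t^{-1}$, and \eqref{exponents} says that
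$\dot y^*=\cV(y^*)$.

\begin{lemma}[The force on the bare tower]\label{lem:force}
We have $|E(U)-JE(Q)|\lesssim t^{-1}$ and
\begin{equation*}
 \lambda_j^{-2}\ip R{\partial_aU}=(\Omega_0\cV(y))_a+O(t^{-1-\delta}).
\end{equation*}
\end{lemma}
\begin{proof}
For $k<j$ and $\tau=\lambda_j/\lambda_k$, equation \eqref{stat} and a change
of variables give
\begin{equation*}
 \ip{\nabla Q_j}{\nabla Q_k}=\cos(\theta_j-\theta_k)I(\tau),\qquad
 I(\tau)=\tau^{\frac\ell2}\int f(Q(x))\overline{Q(\tau x)}\,dx .
\end{equation*}
The integrand is real. The same formula holds for $\tau I'$ with
$(\Lambda Q)(\tau x)$ in place of $Q(\tau x)$. Since $(p-1)\nu>2$, we have
$r^{m+2}|Q|^p\in L^1$. Thus \eqref{jet} implies
\begin{equation}\label{I}
 I(\tau)=C_*\tau^\nu+O(\tau^{\nu+2}),\qquad
 \tau I'(\tau)=\nu C_*\tau^\nu+O(\tau^{\nu+2}).
\end{equation}
The mixed terms in the potential energy are
$O(\int\bar e^{\,p}\underline e\,\frac{dr}r)=O(\eps_1)$. This proves the
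energy bound.

Let $R^{(j)}=R+f'(Q_j)(U-Q_j)$. Where $e_j=\bar e$, Taylor's formula bounds
$r^{\frac{n+2}2}|R^{(j)}|$ by $C\bar e^{\,p-2}\underline e^2$. Elsewhere
$e_j\le\underline e$, and \eqref{Rpoint} bounds it by
$C\bar e^{\,p-1}\underline e$. In both regions
\begin{equation*}
 |R^{(j)}||\partial_aU|\lesssim r^{-n}\eps_j\,\underline e\,\bar e^{\,p-2}.
\end{equation*}
Since $f'(Q_j)\partial_aU=-\Delta\partial_aU$, we conclude that
\begin{equation*}
 \ip R{\partial_aU}=-\sum_{k\ne j}\partial_a\ip{\nabla Q_j}{\nabla Q_k}
 +O(\eps_jt^{-\frac12}).
\end{equation*}
By \eqref{I}, the terms with $k>j$ are $O(\eps_{j+1})$ and those with
$k<j-1$ are $O(\eps_j\eps_{j-1})$. For $j\ge2$ the term $k=j-1$ equals
\begin{equation*}
 -C_*\partial_a\big[\eps_j\cos(\theta_j-\theta_{j-1})\big]
 +O\big(\eps_j\lambda_j^2/\lambda_{j-1}^2\big).
\end{equation*}
The first expression is $\lambda_j^2(\Omega_0\cV)_a$. By \eqref{sizes} and
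$\delta\le\min(\frac12,\frac2{\nu-2})$, all the errors are
$O(\lambda_j^2t^{-1-\delta})$.
\end{proof}

\subsection{Coercivity and the projected inverse}
The first lemma will be applied both to the energy and to the virial
weight.

\begin{lemma}[Weighted coercivity]\label{lem:coer}
Let $\omega(t,x)\ge0$ be bounded. Assume that for each $j$ the function
$\omega(t,\lambda_j^*x)$ tends to a constant $\omega_j$, locally uniformly
in $x\ne0$. For $g\in\cE$,
\begin{equation*}
 \int\omega|\nabla g|^2-\sum_j\omega_j\ip{f'(Q_j)g}g
 \ge c_0\int\omega|\nabla g|^2-C\cO(g)^2-o(1)\|g\|^2 .
\end{equation*}
\end{lemma}
\begin{proof}
Take any sequence of triples $(t,y,g)$ with $t\to\infty$ and $\|g\|=1$.
After extraction, $e^{-i\theta_j}g_{1/\lambda_j}\rightharpoonup g^j$ in
$\cE$ for each $j$. Weak lower semicontinuity on disjoint annuli gives
$\liminf\int\omega|\nabla g|^2\ge\sum_j\omega_j\|g^j\|^2$. Also
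$\ip{f'(Q_j)g}g\to\ip{f'(Q)g^j}{g^j}$ and $\ip gZ_j\to\ip{g^j}Z$. It
remains to apply \eqref{coer1} to each $g^j$, multiply by $\omega_j$, and
sum.
\end{proof}

\begin{lemma}[The inverse at two regularities]\label{lem:inverse}
Let $t$ be large. For each $S\in\dot H^{-1}$ there is a unique pair
$(g,\mu)\in\cE_y\times\R^{2J}$ with
\begin{equation}\label{bordered}
 L_Ug=S+i\sum_b\mu_b\partial_bU ,
\end{equation}
and $\|g\|\lesssim\|S\|_{\dot H^{-1}}$. If in addition $S\in L^2$ and
$g\in\dot H^2$, then $\|\Delta g\|_2\lesssim\|S\|_2$.
\end{lemma}
\begin{proof}
We prove $\|g\|_{\dot H^s}\lesssim\|S\|_{\dot H^{s-2}}$ for $s=1,2$.
Otherwise there is a sequence with $t\to\infty$, $\|g\|_{\dot H^s}=1$ and
$S\to0$ in $\dot H^{s-2}$. By Hardy's inequality or \eqref{rellich},
$\|g/r^s\|_2\lesssim1$. We pair \eqref{bordered} with
$\lambda_j^{1-s}\partial_aU$, which is bounded in $\dot H^{2-s}$. By
\eqref{Rnorm}, $\lambda_j^{1-s}\ip g{\partial_aR}\to0$. Let $k$ be the
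bubble to which $b$ belongs. By \eqref{overlap}, the resulting system for
the numbers $\lambda_k^{3-s}\mu_b$ has matrix $\Omega_0+O(t^{-1})$, so they
tend to zero. Since $\|\partial_bU\|_{\dot H^{s-2}}\lesssim\lambda_k^{3-s}$,
we obtain $L_Ug\to0$ in $\dot H^{s-2}$.

We pull $g$ back to the $j$th frame, preserving its $\dot H^s$ norm. After
extraction it converges to some $g^j$, weakly in $r^sL^2$ and strongly in
$L^2$ on compact annuli. Then $Lg^j=0$ off the origin. Since
$r^sQ,r^s\Lambda Q\in L^2$, the limit is orthogonal to $Q$ and $i\Lambda Q$.

We claim that $g^j\in\cE$, which is clear if $s=1$. If $s=2$, then
$rf'(Q)g^j\in L^2$, so some $\tilde g\in\cE$ solves
$-\Delta\tilde g=f'(Q)g^j$. The difference $g^j-\tilde g$ is harmonic off
the origin and belongs to $(r+r^2)L^2$. Its spherical components are
combinations of $r^{-\frac\ell2\pm\nu'}$ with $\nu'\ge\nu$, and no nonzero
combination lies in that space. Hence $g^j=\tilde g$.

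Proposition~\ref{pr:kernel} now gives $g^j=0$ for every $j$. Since $\bar e$
is small outside large annuli about the $J$ scales, it follows that
\begin{equation*}
 \|f'(U)g\|_{\dot H^{s-2}}\lesssim\|\bar e^{\,p-1}g/r^s\|_2\longrightarrow0 .
\end{equation*}
Thus $\Delta g\to0$ in $\dot H^{s-2}$, a contradiction. On $\cE_y$ the form
of $L_U$ is a compact perturbation of the scalar product, so the estimate
for $s=1$ also gives existence and uniqueness.
\end{proof}

\subsection{The forces in the presence of a remainder}
We write
\begin{equation}\label{expand}
 E'(U+g)=R+L_Ug-N,\qquad N=f(U+g)-f(U)-f'(U)g .
\end{equation}

\begin{proposition}[Forces at all scales]\label{pr:force}
Let $g\in\cE_y\cap\dot H^2$, and suppose that for some $\mu\in\R^{2J}$,
\begin{equation*}
 E'(U+g)=S+i\sum_b\mu_b\partial_bU,\qquad
 \|g\|\lesssim t^{-\frac12},\qquad\|S\|_2\lesssim t^{-\frac34}.
\end{equation*}
Then $\|\Delta g\|_2\lesssim t^{-\frac34}$ and
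\begin{equation}\label{force}
 \lambda_j^{-2}\ip{E'(U+g)}{\partial_aU}=(\Omega_0\cV(y))_a+O(t^{-1-\delta}).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{decay}, $|N|\lesssim(r^{-\frac\ell2}+|g|)^{p-2}|g|^2$. Hence
$|N|\le\eps r^{-2}|g|+C_\eps|g|^p$ for every $\eps>0$. The embedding
$\dot H^{1+1/p}\subset L^{2p}$ gives
$\||g|^p\|_2\lesssim\|g\|^{p-1}\|\Delta g\|_2$. With \eqref{rellich} we
obtain $\|N\|_2\le o(1)\|\Delta g\|_2$. Lemma~\ref{lem:inverse} with source
$S-R+N$, together with \eqref{Rnorm}, proves the first assertion.

Next, $|\partial_aU|\lesssim r^{-\frac\ell2}\lambda_j^2/r^2$. By the
inequalities of H\"older and Sobolev and by \eqref{rellich},
\begin{equation*}
 |\ip N{\partial_aU}|\lesssim\lambda_j^2\int\big(r^{-2}+|g|^{p-1}\big)
 \Big|\frac gr\Big|^2\lesssim\lambda_j^2\|g/r\|^2
 \lesssim\lambda_j^2\|\Delta g\|_2^2\lesssim\lambda_j^2t^{-\frac32}.
\end{equation*}
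By \eqref{Rnorm}, the term $\ip{L_Ug}{\partial_aU}=\ip g{\partial_aR}$ has
the same bound. Lemma~\ref{lem:force} completes the proof.
\end{proof}

\section{The time derivative, scale selection and the exact tower}
\label{sec:dynamics}

We construct solutions backward from a large time $T$, with bounds
independent of $T$. Sections~\ref{sec:mod} and~\ref{sec:energy} prove the
a priori estimates. Section~\ref{sec:data} provides the terminal data, and
Section~\ref{sec:select} selects among them.

\subsection{The Cauchy problem and the a priori estimates}
We use the following local theory \cite{CW,KM,TV}. For each $K$ there is
$\eta_0>0$ such that data with $\|u_0\|\le K$ and
$\|e^{it\Delta}u_0\|_{L^{2p}(I\times\R^n)}\le\eta_0$ generate a unique
strong solution on the interval $I\ni0$. On compact parts of its lifespan
the solution is a locally Lipschitz function of the data, in $\dot H^1$ and
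in $H^1$, and of a forcing term in $L^1_tH^1$.

We also need persistence of $H^3$, which follows by differentiation in time
as in \cite{Kato}. If $u(T)\in H^3$, the constant function $u(T)$ solves
\eqref{nls} up to an error in $H^1$. Hence
$\|u(t+\tau)-u(t)\|_{H^1}\lesssim|\tau|$, first at $t=T$ and then on
compact intervals. Since $2^*>\frac n2$, elliptic regularity \cite{BK} for
$-\Delta u=f(u)+iu_t$ bounds $u$ in $L^\infty$ and then in $H^3$. The
function $w=u_t$ solves
\begin{equation}\label{lin}
 iw_t=-\Delta w-f'(u)w ,
\end{equation}
and $f'(u)w$ is locally bounded in $H^1$. Duhamel's formula now gives
$w\in C_tH^1$, hence $u\in C_tH^3$ and $f'(u)w\in C_tH^1$. This regularity
justifies the quadratic identities for $w$ below.

For such a solution we write
\begin{equation}\label{decomp}
 u=U(y)+g,\qquad g\in\cE_y,\qquad y-y^*=(\xi_j,\zeta_j)_{1\le j\le J}.
\end{equation}
After its rows are divided by $\lambda_j^2$, the Jacobian in $y$ of the
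constraints $\ip{u-U(y)}{i\partial_aU(y)}=0$ is $\Omega+O(\|g\|)$. Thus a
decomposition with small $g$ at one time continues uniquely, with
$y\in C^1$, and depends continuously on the solution in $C_t\dot H^1$. We
measure the time derivative in the reference frames, marked by a star,
through
\begin{equation*}
 h=t\,\partial_t(u-U^*)=tu_t-\sum_j\alpha_j(\Lambda Q)_j^*,\qquad
 z_j^\pm=\ip{tu_t}{Y^\pm}_j^* .
\end{equation*}
Fix $\delta>\delta_1>\dots>\delta_J=\frac\delta2$. For $0<\eta<1$ we
consider the bounds
\begin{equation}\label{boot}
 \|g\|\le t^{-\frac13},\qquad\|h\|\le\eta,\qquad
 |\xi_j|,|\zeta_j|\le t^{-\delta_j},\qquad|z_j^\pm|\le\eta^2 ,
\end{equation}
and the terminal conditions
\begin{equation}\label{terminal}
 |E(u)-JE(Q)|\le C_1T^{-1},\qquad\|h(T)\|\le C_1\eta^2 .
\end{equation}

\begin{proposition}[A priori estimates]\label{pr:boot}
Fix $C_1$, then take $\eta$ small and $T_0$ large. Let an $H^3$ solution
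satisfy \eqref{terminal}, and \eqref{decomp}--\eqref{boot} on
$[t_1,T]\subset[T_0,\infty)$. On this interval,
\begin{gather}
 \|g\|\lesssim t^{-\frac12},\qquad
 \|u_t\|_2+\|\Delta g\|_2\lesssim t^{-\frac34},\label{gbound}\\
 t\dot\xi_j=-(\nu-2)\alpha_j\xi_j+o(t^{-\delta_j}),\qquad
 t\dot\zeta_j=\nu\alpha_j\zeta_j+o(t^{-\delta_j}),\label{odes}\\
 (\lambda_j^*)^2\dot z_j^\pm=\pm\gamma z_j^\pm+o(1),\label{zode}\\
 \|h\|\le\frac\eta2 .\label{hbound}
\end{gather}
\end{proposition}

The implicit constants and the terms $o(1)$ below do not depend on $\eta$,
$T$ or the solution. We choose $T_0$ after $\eta$, so we may assume that
each term $o(1)$ is at most $\eta^4$.

\subsection{The modulation equations}\label{sec:mod}
We prove \eqref{gbound}--\eqref{zode}. By \eqref{boot},
$\|u_t\|\lesssim t^{-1}$. We pair $iu_t=R+L_Ug-N$ with $iY_j^\pm$. The
contributions of $u_t$ and $R$ are $O(t^{-1})$, and that of $N$ is
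$O(\|g\|^2)$. By \eqref{modes} and \eqref{decouple}, the remaining term is
$\pm\gamma\ip g{Y^\pm}_j+o(1)\|g\|$. Since $g\in\cE_y$, this gives
$\cO(g)\le Ct^{-1}+o(1)\|g\|$. Now
\begin{equation*}
 E(u)-E(U)=\ip Rg+\tfrac12\ip{L_Ug}g+O(\|g\|^3).
\end{equation*}
The left side is $O(t^{-1})$ by \eqref{terminal} and
Lemma~\ref{lem:force}. Lemma~\ref{lem:coer} with $\omega=1$ therefore gives
$\|g\|^2\lesssim t^{-1}$. By \eqref{expand} and interpolation,
\begin{equation*}
 \|u_t\|_2^2\le\|E'(u)\|_{\dot H^{-1}}\|u_t\|\lesssim t^{-\frac12}\,t^{-1}.
\end{equation*}
Proposition~\ref{pr:force} applies with $S=iu_t$ and $\mu=0$, and
\eqref{gbound} follows.

We pair $ig_t+i\sum_b\dot y_b\partial_bU=E'(u)$ with $\partial_aU$. The
derivative of the constraint gives
\begin{equation}\label{constraint}
 \ip{ig_t}{\partial_aU}=\sum_b\dot y_b\ip g{i\partial_b\partial_aU}
 =O(\lambda_j^2\|g\||\dot y|).
\end{equation}
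By \eqref{Omega} and \eqref{force},
$\dot y=\cV(y)+O(t^{-1-\delta})$. This proves \eqref{odes} for $j=1$, where
$\alpha_1=0$. For $j\ge2$ it reads
\begin{align*}
 t\dot\xi_j&=\alpha_j-\alpha_je^{(\nu-2)\xi_j-\nu\xi_{j-1}}
 \cos(\zeta_j-\zeta_{j-1})+O(t^{-\delta}),\\
 t\dot\zeta_j&=\nu\alpha_je^{(\nu-2)\xi_j-\nu\xi_{j-1}}
 \sin(\zeta_j-\zeta_{j-1})+O(t^{-\delta}).
\end{align*}
Since $\delta_j<\delta_{j-1}<\delta$, we obtain \eqref{odes}.

For \eqref{zode} we differentiate the definition of $z_j^\pm$. The
derivative of the test $t(\lambda_j^*)^{-2}(Y^\pm)_j^*$ contributes
$O(t^{-1})$, because $rY^\pm\in L^2$ implies
$Y^\pm,\Lambda Y^\pm\in\dot H^{-1}$. By \eqref{lin}, \eqref{decouple} and
\eqref{modes}, the other term is $(\lambda_j^*)^{-2}$ times
\begin{equation*}
 \ip{(-\Delta-f'(u))(tu_t)}{i(Y^\pm)_j^*}=\pm\gamma z_j^\pm+o(1).
\end{equation*}

We record one consequence. By \eqref{odes}, $\|h-tg_t\|=o(1)$. The tests at
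$y$ and at $y^*$ differ by $o(1)$ in $\dot H^{-1}$. Hence
\eqref{constraint} gives $\ip hQ_j^*=o(1)$ and $\ip h{i\Lambda Q}_j^*=o(1)$.
By \eqref{modes} and \eqref{decouple}, $\ip h{Y^\pm}_j^*=z_j^\pm+o(1)$.
Therefore
\begin{equation}\label{Oh}
 \cO^*(h)\lesssim\eta^2 .
\end{equation}

\subsection{A backward energy estimate for the time derivative}
\label{sec:energy}
We now prove \eqref{hbound}. In this subsection all frames are the
reference frames, and we omit the star on the profiles. Let $\Theta$ be
smooth and nondecreasing, zero on $(-\infty,0]$, constant near $+\infty$,
and such that $\Theta(\alpha_j)=\alpha_j$ for every $j$. Put
\begin{equation*}
 \omega(t,x)=\Theta\Big(-\frac{\log r}{\log t}\Big),\qquad B=\omega x .
\end{equation*}
The vector field $B$ is smooth and supported in $r\le1$. The weight
satisfies the hypothesis of Lemma~\ref{lem:coer} with $\omega_j=\alpha_j$,
and
\begin{equation}\label{omega}
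 t|\partial_t\omega|+|(r\partial_r)^d\omega|\lesssim\frac1{\log t},
 \qquad1\le d\le3 .
\end{equation}
We write $Z_j=(\Lambda Q)_j$ and introduce the symmetric trilinear forms
$\cT_j(v,v',v'')=\ip{f''(Q_j)(v,v')}{v''}$. With $w=u_t$, our functional is
\begin{equation*}
 \cF=K+\frac3{2t}P-D,
\end{equation*}
where
\begin{gather*}
 K=\tfrac12\|w\|^2-\tfrac12\ip{f'(u)w}w,\qquad
 P=\Im\int\bar w\,B\cdot\nabla w,\\
 D=\frac3{2t^2}\sum_j\alpha_j^2\,\cT_j(Z_j,Z_j,u-U^*).
\end{gather*}

\begin{lemma}\label{lem:F}
Under the hypotheses of Proposition~\ref{pr:boot},
\begin{align}
 t^2\cF&=\frac12\Big(\|h\|^2-\sum_j\ip{f'(Q_j)h}h\Big)+o(1),\label{Fvalue}\\
 t^3\dot\cF&=3\Big(\int\omega|\nabla h|^2-\sum_j\alpha_j\ip{f'(Q_j)h}h\Big)
 +O(\|h\|^3)+o(1).\label{Fdot}
\end{align}
\end{lemma}
\begin{proof}
Put $v=tw=h+\sum_j\alpha_jZ_j$, so that $\|v\|\lesssim1$. Hardy's
inequality gives $|P|\lesssim t^{-2}$, and $D=o(t^{-2})$. Formula
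\eqref{Fvalue} follows from \eqref{decouple} and $L\Lambda Q=0$.

For \eqref{lin}, the energy and virial identities are
$\dot K=-\frac12\ip{f''(u)(w,w)}w$ and
\begin{align*}
 \dot P={}&2\sum_{k,l}\Re\int\partial_kB_l\,\partial_kw\,\partial_l\bar w
 -\frac12\int(\Delta\operatorname{div}B)|w|^2\\
 &+\ip{f''(u)(w,w)}{B\cdot\nabla u}+\Im\int\bar w\,\partial_tB\cdot\nabla w .
\end{align*}
By \eqref{omega} and Hardy's inequality,
\begin{equation}\label{KP}
 t^3\frac d{dt}\Big(K+\frac3{2t}P\Big)
 =3\int\omega|\nabla v|^2+\frac12\ip{f''(u)(v,v)}{3B\cdot\nabla u-v}+o(1).
\end{equation}
By \eqref{gbound}, $\|B\cdot\nabla g\|_{2^*}\lesssim\|\Delta g\|_2=o(1)$.
Dominated convergence in each frame then gives
\begin{equation*}
 B\cdot\nabla u=\sum_j\alpha_j\Big(Z_j-\frac\ell2Q_j\Big)+o(1)
 \quad\text{in }L^{2^*}.
\end{equation*}
Put $v_j=h+\alpha_jZ_j$. The homogeneity of $f'$ and $\ell(p-1)=4$ give
$\frac\ell2\cT_j(v_j,v_j,Q_j)=2\ip{f'(Q_j)v_j}{v_j}$. By \eqref{decouple},
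the right side of \eqref{KP} is, up to $o(1)$,
\begin{equation*}
 3\Big(\int\omega|\nabla v|^2-\sum_j\alpha_j\ip{f'(Q_j)v_j}{v_j}\Big)
 +\frac12\sum_j\cT_j(v_j,v_j,3\alpha_jZ_j-v_j).
\end{equation*}
We have $\|(\omega-\alpha_j)\nabla Z_j\|_2=o(1)$ and
$-\Delta Z_j=f'(Q_j)Z_j$. In the parenthesis we may therefore replace both
$v$ and $v_j$ by $h$, with error $o(1)$. In the last sum the terms
quadratic in $h$ cancel, which is the reason for the coefficient
$\frac3{2t}$ in $\cF$:
\begin{equation*}
 \frac12\cT_j(v_j,v_j,3\alpha_jZ_j-v_j)=\alpha_j^3\cT_j(Z_j,Z_j,Z_j)
 +\frac32\alpha_j^2\cT_j(Z_j,Z_j,h)-\frac12\cT_j(h,h,h).
\end{equation*}
Let $\Phi=f''(Q)(\Lambda Q,\Lambda Q)$. Two derivatives of \eqref{stat} in
the scale give $\Phi=L\Lambda^2Q$. Hence
$\cT_j(Z_j,Z_j,Z_j)=\ip{L\Lambda^2Q}{\Lambda Q}=0$.

It remains to remove the term linear in $h$. Explicitly,
$\Phi=p(p-1)e^{im\phi}|Q|^{p-2}|\Lambda Q|^2$, so \eqref{decay} gives
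$|\Phi|+|x\cdot\nabla\Phi|\lesssim|Q|^p$. The time derivative of the
functional $\cT_j(Z_j,Z_j,\cdot)$ thus has norm $O(t^{-1})$ on $\cE$. Since
$\partial_t(u-U^*)=h/t$ and $\|u-U^*\|=o(1)$,
\begin{equation*}
 t^3\dot D=\frac32\sum_j\alpha_j^2\cT_j(Z_j,Z_j,h)+o(1).
\end{equation*}
Subtracting this identity proves \eqref{Fdot}.
\end{proof}

By Lemma~\ref{lem:coer}, \eqref{Oh} and \eqref{Fdot}, we have
$\dot\cF\ge-C\eta^3t^{-3}$. By \eqref{terminal} and \eqref{Fvalue},
$\cF(T)\le C\eta^4T^{-2}$. Integration from $t$ to $T$ gives
$t^2\cF(t)\le C\eta^3$. We apply Lemma~\ref{lem:coer} with $\omega=1$ to
\eqref{Fvalue} and obtain $\|h\|^2\le C\eta^3$. For small $\eta$ this is
\eqref{hbound}, and Proposition~\ref{pr:boot} is proved.\qed

\subsection{The terminal data}\label{sec:data}
The choice $u(T)=U^*(T)$ would give only $\|h(T)\|=O(1)$. We prescribe the
time derivative instead. The variables which are unstable in the backward
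direction form the vector
\begin{equation*}
 X(t)=\big((t^{\delta_j}\xi_j)_{2\le j\le J},\ (\eta^{-2}z_j^-)_{1\le j\le J}\big)
 \in\R^{2J-1}.
\end{equation*}

\begin{lemma}[Prepared data]\label{lem:data}
There is $C_1$ with the following property. For $0<\eta<1$ and $T$ large
depending on $\eta$, there are data $u(T)=U(y)+g\in H^3$ with $g\in\cE_y$,
indexed by $\beta\in[-2,2]^{2J-1}$ and continuous in $\beta$ for the norm of
$\cE$. They satisfy \eqref{terminal} and, uniformly in $\beta$ as
$T\to\infty$,
\begin{equation*}
 \|g\|_{H^1}\lesssim T^{-1},\qquad\xi_1=\zeta_j=0,\qquad z_j^+=o(1),\qquad
 X(T)=\beta+o(1).
\end{equation*}
\end{lemma}
\begin{proof}
Write $\beta=((\beta_j)_{j\ge2},(\beta_j')_{j\ge1})$, and define $y$ by
$\xi_1=\zeta_j=0$ and $\xi_j=\beta_jT^{-\delta_j}$ for $j\ge2$. Choose
$G\in C_c^\infty\cap\cE$ with $\ip G{Y^-}=1$ and $\ip G{Y^+}=0$. We solve
\begin{equation}\label{dataeq}
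 E'(U+g)=S+i\sum_b\mu_b\partial_bU=:\widetilde S,\qquad
 S=\frac{i\eta^2}T\sum_j\beta_j'G_j,\qquad g\in\cE_y .
\end{equation}
The source $S-R$ is $O(T^{-1})$ in $\dot H^{-1}$. The map $g\mapsto N$ is of
class $C^1$ from $\cE$ to $\dot H^{-1}$, with derivative $O(\|g\|)$. By
\eqref{expand}, Lemma~\ref{lem:inverse} and the contraction principle, there
is a unique small solution, and $\|g\|\lesssim T^{-1}$. It is continuous in
$\beta$ by the implicit function theorem. The energy bound in
\eqref{terminal} follows from Lemma~\ref{lem:force}.

The function $u=U+g$ solves $-\Delta u=|u|^{p-1}u+\widetilde S$, with
$|u|^{p-1}\in L^{n/2}$ and $\widetilde S\in H^1\cap L^\infty$. By \cite{BK}
and local elliptic estimates, $u$ is bounded. Thus $\Delta u\in H^1$, and
Proposition~\ref{pr:force} applies. We pair \eqref{dataeq} with
$\lambda_j^{-2}\partial_aU$ and use $\|S\|\lesssim\eta^2/T$. By
\eqref{force} and \eqref{Omega},
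\begin{equation*}
 \mu=\cV(y)+O(\eta^2/T)=\dot y^*(T)+O(\eta^2/T).
\end{equation*}
The solution of \eqref{nls} with these data has
\begin{equation*}
 Tu_t(T)=-iT\widetilde S=T\sum_b\mu_b\partial_bU+\eta^2\sum_j\beta_j'G_j .
\end{equation*}
Hence $\|h(T)\|\lesssim\eta^2$. By \eqref{modes} and \eqref{decouple},
$z_j^+=o(1)$ and $z_j^-=\eta^2\beta_j'+o(1)$.

To bound the mass of $g$, we apply \eqref{weighted} with $\chi=\min(r,r_0)$
to the equation $-\Delta g=f(U+g)-f(U)+\widetilde S-R$. Since
$r^4|U|^{p-1}\lesssim1$, we obtain
\begin{equation*}
 \|\chi g\|^2\lesssim\|g\|^2+\|g\|^{p-1}\|\chi g\|^2
 +\|r^2(\widetilde S-R)\|_2\|\chi g\| .
\end{equation*}
Here $\|r^2(\widetilde S-R)\|_2\lesssim T^{-1}$ by \eqref{Rnorm} and the
bound on $\mu$. Thus $\|\chi g/r\|_2\lesssim\|\chi g\|\lesssim T^{-1}$.
Letting $r_0\to\infty$ gives $\|g\|_2\lesssim T^{-1}$, and so $u\in H^3$.
\end{proof}

\subsection{Selection of the scales and passage to the limit}
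\label{sec:select}
We fix $C_1$ from Lemma~\ref{lem:data}, and then $\eta$ and $T_0$ from
Proposition~\ref{pr:boot}.

\begin{proposition}[A solution on each finite interval]\label{pr:finite}
For every sufficiently large $T$ there is $\beta$ such that the solution
with the data of Lemma~\ref{lem:data} exists and satisfies \eqref{boot} on
$[T_0,T]$.
\end{proposition}
\begin{proof}
Suppose \eqref{boot} holds on $(t_1,T]$ with $t_1\ge T_0$. Then $u(t)$ stays
within $T_0^{-1/3}$ of a compact subset of $\cE$, and $\|u(t)\|\le J\|Q\|+1$.
For large $T_0$, Strichartz estimates and the local theory give a uniform
existence time from each of these data. The solution and its decomposition
therefore extend past $t_1$.

We next determine which bounds in \eqref{boot} can be attained. Those on $g$
and $h$ are strict by \eqref{gbound} and \eqref{hbound}. Let $\varpi$ be one
of $t^{\delta_1}\xi_1$, $t^{\delta_j}\zeta_j$ and $\eta^{-2}z_j^+$. By
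\eqref{odes} and \eqref{zode}, $\varpi\dot\varpi>0$ whenever $|\varpi|=1$.
Since $|\varpi(T)|<1$ and $|\varpi|\le1$ on $[t_1,T]$, this forces
$|\varpi(t_1)|<1$. If instead $\varpi$ is a component of $X$, the same
equations and $(\nu-2)\alpha_j\ge1>\delta_j$ for $j\ge2$ give
\begin{equation}\label{transversal}
 |\varpi|=1\quad\Longrightarrow\quad\varpi\dot\varpi<0 .
\end{equation}
Thus \eqref{boot} persists backward until $|X|_\infty$ reaches one or $t$
reaches $T_0$.

Assume that the proposition fails. For each $\beta$ let $t_1(\beta)$ be the
largest time in $[T_0,T]$ at which $|X|_\infty\ge1$. The vector $X(t)$ is a
continuous function of $u(t)\in\cE$, since $z_j^-$ is a pairing of
$-iE'(u)\in\dot H^{-1}$ with an element of $\cE$. If $|X(T)|_\infty>1$, then
$t_1=T$ for all nearby parameters. Otherwise $|X|_\infty<1$ on $(t_1,T]$,
and by \eqref{transversal} $|X|_\infty>1$ just before $t_1$. Continuous
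dependence on the data shows in both cases that $t_1(\beta)$ is continuous.

The map $\beta\mapsto X(t_1(\beta))$ is therefore continuous and has no
zero on $[-2,2]^{2J-1}$. On the boundary of the cube we have $t_1=T$, and
the map equals $\beta+o(1)$. Its Brouwer degree is one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:tower} and~\ref{th:growth}]
Let $u^T$ be the solution of Proposition~\ref{pr:finite}. By \eqref{boot},
\eqref{gbound} and $Q,\Lambda Q\in H^2$, it satisfies on $[T_0,T]$
\begin{equation}\label{uniform}
 \|u^T-U^*\|\lesssim t^{-\frac\delta2},\qquad
 \|\Delta(u^T-U^*)\|_2\lesssim t^{\alpha_J-\frac\delta2},\qquad
 \|u^T_t\|_{H^1}\lesssim t^{-\frac34}.
\end{equation}
By Lemma~\ref{lem:data}, its conserved mass tends to $M$ as $T\to\infty$.
By the Arzel\`a--Ascoli and Rellich theorems, a sequence of these solutions
converges in $H^1_{\rm loc}$, locally uniformly in time, and weakly in $H^2$
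at each time. The limit $u$ solves \eqref{nls} in distributions, satisfies
\eqref{uniform} on $[T_0,\infty)$, and has mass at most $M$. It is Lipschitz
with values in $H^1$ and locally bounded in $H^2$, so it is a strong
solution. Elliptic regularity and the persistence of $H^3$ give
$u\in C([T_0,\infty);H^3)$. The first bound in \eqref{uniform} is
\eqref{tower}, and Lemma~\ref{lem:force} gives
$E(u)=\lim E(U^*(t))=JE(Q)$.

By \eqref{tower}, $u(t)$ is bounded in $H^1$ and converges weakly to $Q$.
Since $\|u(t)\|_2\le\|Q\|_2$, the convergence is strong in $L^2$ and the mass
equals $M$. Interpolation gives convergence in $H^s$ for $s<1$. For
$1<s\le2$, interpolation in \eqref{uniform} gives
$\|u-U^*\|_{\dot H^s}=o(t^{(s-1)\alpha_J})$. The $j$th bubble has
$\dot H^s$ norm $c_j^{1-s}t^{(s-1)\alpha_j}\|Q\|_{\dot H^s}$, so the last
one dominates. This proves \eqref{growth}. The final assertion of
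Theorem~\ref{th:growth} follows because $\alpha_J\to\infty$.
\end{proof}

\appendix
\section{The linearized kernel of the vortex}\label{app}

We prove Proposition~\ref{pr:kernel}. Under \eqref{reduction}, the forms of
$L_-$ and $L_+$ become those of
\begin{equation*}
 \mathcal L_-=-\Delta_\HH+\kappa-q^{p-1},\qquad
 \mathcal L_+=-\Delta_\HH+\kappa-pq^{p-1}.
\end{equation*}
Their essential spectrum in $L^2(\HH)$ is $[m^2,\infty)$. The positive
function $q$ is the ground state of $\mathcal L_-$, which proves the first
assertion. Minimality of $q$ implies $\mathcal L_+\ge0$ on the hyperplane
$\int_\HH q^p\psi=0$. Since $\mathcal L_+q=-(p-1)q^p$, the operator
$\mathcal L_+$ has exactly one negative eigenvalue. We decompose its kernel
into spherical harmonics about the point $(1,0)$.

\subsection{The nonradial sectors}
In degree $d$ the radial operator acquires the potential
$d(d+\ell-1)/\sinh^2s$. Differentiation of \eqref{ode} shows that $q'$ is a
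zero mode for $d=1$. It has one sign, so it is the simple ground state in
that sector, and the sectors $d\ge2$ have no kernel. Among the harmonics of
degree one, those invariant under all orthogonal maps of $x'$ form a line.
This line corresponds to $\Lambda Q$.

\subsection{The radial sector}
We adapt the oscillation argument used in Euclidean space in \cite{CGNT}.
Suppose $\psi\ne0$ is a radial zero mode. It is the second radial
eigenfunction, so it changes sign exactly once, at some $s_0>0$. As in
Lemma~\ref{lem:profile}, $|\psi|+|\psi'|\lesssim e^{-\nu s}$.

Put $\Sigma=\sinh^\ell s$. If $a'-\ell\coth s\;a$ is constant, a direct
computation from \eqref{ode} gives
\begin{equation}\label{comm}
 \mathcal L_+(aq')=2a'q^p\,b,\qquad b=1-\kappa q^{1-p}.
\end{equation}
The function $q$ is analytic, monotone and nonconstant, so $b$ is strictly
decreasing. We use the two choices
\begin{equation*}
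 a_1=\Sigma,\qquad
 a_2=\Sigma(s)\int_s^\infty\frac{ds'}{\Sigma(s')}
 =\int_0^1\frac{\tau^{\ell-1}\sinh s}{(\tau^2+\sinh^2s)^{1/2}}\,d\tau ,
\end{equation*}
where $\tau=\sinh s/\sinh s'$. The derivative $a_1'$ is positive and
increasing on $(0,\infty)$. The derivative
\begin{equation*}
 a_2'=\int_0^1\frac{\tau^{\ell+1}\cosh s}{(\cosh^2s-1+\tau^2)^{3/2}}\,d\tau
\end{equation*}
is positive and decreasing, since the integrand decreases in $\cosh s$.

We test \eqref{comm} against $\psi\,\Sigma\,ds$. The boundary term at zero
vanishes because $a\to0$ and $a'=O(|\log s|)$. The boundary term at infinity
is $O(e^{2(\ell-\nu)s})$ and vanishes because $\nu>3\ge\ell$. Testing
$\mathcal L_+q=-(p-1)q^p$ in the same way, we obtain for both choices of $a$
\begin{equation}\label{orth}
 \int_0^\infty\big[a'(s)b(s)-a'(s_0)b(s_0)\big]\,q^p\psi\,\Sigma\,ds=0 .
\end{equation}
If $b(s_0)\ge0$ we take $a=a_2$, and if $b(s_0)<0$ we take $a=a_1$. In
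either case the bracket is positive for $s<s_0$ and negative for $s>s_0$.
The integrand in \eqref{orth} then has one sign, a contradiction. This
proves Proposition~\ref{pr:kernel}.\qed

\section*{Statement on use of AI}
This paper was written by an AI system. No step of the proofs relies on
numerical computation.

\begin{thebibliography}{99}

\bibitem{BK}
H.~Brezis and T.~Kato, \emph{Remarks on the Schr\"odinger operator with
singular complex potentials}, J. Math. Pures Appl. \textbf{58} (1979),
137--151.

\bibitem{CW}
T.~Cazenave and F.~B.~Weissler, \emph{The Cauchy problem for the critical
nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14}
(1990), 807--836.

\bibitem{CGNT}
S.-M.~Chang, S.~Gustafson, K.~Nakanishi and T.-P.~Tsai, \emph{Spectra of
linearized operators for NLS solitary waves}, SIAM J. Math. Anal.
\textbf{39} (2007), 1070--1111.

\bibitem{CHS}
X.~Chen, J.~Holmer and S.~Shen, \emph{Conformal oscillation, a global Kelvin
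tower, and concentric Type II blow-up for the three-dimensional quintic wave
equation}, arXiv:2611.41699 (2026).

\bibitem{CMM}
R.~C\^ote, Y.~Martel and F.~Merle, \emph{Construction of multi-soliton
solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat.
Iberoam. \textbf{27} (2011), 273--302.

\bibitem{DMW}
M.~del Pino, M.~Musso and J.~Wei, \emph{Existence and stability of infinite
time bubble towers in the energy critical heat equation}, Anal. PDE
\textbf{14} (2021), 1557--1598.

\bibitem{DM}
T.~Duyckaerts and F.~Merle, \emph{Dynamic of threshold solutions for
energy-critical NLS}, Geom. Funct. Anal. \textbf{18} (2009), 1787--1840.

\bibitem{GS}
D.~Ganguly and K.~Sandeep, \emph{Nondegeneracy of positive solutions of
semilinear elliptic problems in the hyperbolic space}, Commun. Contemp.
Math. \textbf{17} (2015), 1450019.

\bibitem{HK}
S.~Hwang and K.~Kim, \emph{Construction of infinite time bubble tower
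solutions to critical wave maps equation}, arXiv:2603.01793 (2026).

\bibitem{J}
J.~Jendrej, \emph{Construction of two-bubble solutions for the
energy-critical NLS}, Anal. PDE \textbf{10} (2017), 1923--1959.

\bibitem{JLX}
J.~Jendrej, X.~Li and G.~Xu, \emph{Construction of two-bubble solutions for
the energy-critical NLS in dimension 6}, arXiv:2608.16186 (2026).

\bibitem{Kato}
T.~Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst.
H.~Poincar\'e Phys. Th\'eor. \textbf{46} (1987), 113--129.

\bibitem{KM}
C.~E.~Kenig and F.~Merle, \emph{Global well-posedness, scattering and
blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation
in the radial case}, Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{Kim}
T.~Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow
and the radial energy-critical nonlinear heat equation in low dimensions},
arXiv:2608.22447 (2026).

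\bibitem{MS}
G.~Mancini and K.~Sandeep, \emph{On a semilinear elliptic equation in
$\mathbb H^n$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008),
635--671.

\bibitem{Martel}
Y.~Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical
and critical generalized Korteweg--de Vries equations}, Amer. J. Math.
\textbf{127} (2005), 1103--1140.

\bibitem{Merle}
F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points
for the Schr\"odinger equation with critical nonlinearity}, Comm. Math.
Phys. \textbf{129} (1990), 223--240.

\bibitem{OP}
C.~Ortoleva and G.~Perelman, \emph{Nondispersive vanishing and blow up at
infinity for the energy critical nonlinear Schr\"odinger equation in
$\R^3$}, Algebra i Analiz \textbf{25} (2013), 162--192.

\bibitem{RR}
P.~Rapha\"el and I.~Rodnianski, \emph{Stable blow up dynamics for the
critical co-rotational wave maps and equivariant Yang--Mills problems},
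Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 1--122.

\bibitem{RS}
P.~Rapha\"el and J.~Szeftel, \emph{Existence and uniqueness of minimal
blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math.
Soc. \textbf{24} (2011), 471--546.

\bibitem{Schmid}
T.~Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear
Schr\"odinger equation}, preprint (2023).

\bibitem{Shen}
R.~Shen, \emph{Nonexistence of multi-bubble radial solutions to the 3D
energy critical wave equation}, arXiv:2603.21602 (2026).

\bibitem{SWY}
L.~Sun, J.~Wei and W.~Yang, \emph{On Brezis' first open problem: a complete
solution}, arXiv:2503.06904 (2025).

\bibitem{TV}
T.~Tao and M.~Visan, \emph{Stability of energy-critical nonlinear
Schr\"odinger equations in high dimensions}, Electron. J. Differential
Equations (2005), No.~118.

\bibitem{Yin}
Y.~Yin, \emph{Construction of infinite time bubble tower solutions for
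energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075 (2026).

\bibitem{Yuan}
X.~Yuan, \emph{Construction of excited multi-solitons for the focusing 4D
cubic wave equation}, J. Funct. Anal. \textbf{282} (2022), Art.~109336.

\end{thebibliography}
\end{document}
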